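\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pl}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}

\title{A linear PDE for the two-time distribution\\ of the Airy$_\beta$ process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Airy$_\beta$ process is the scaling limit of the top particle in Dyson's Brownian motion at inverse temperature $\beta$. For every $\beta>0$, we show that its two-time density is a boundary value of the unique positive, square integrable solution of an explicit pair of linear second order PDE's. The case $\beta=1$ describes the largest eigenvalues of two coupled real symmetric Gaussian matrices. The equations are the edge limit of a linear system that holds for any number of particles and any number of times.

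From the PDE's we derive the large time expansion of the joint distribution, and we prove that the covariance is asymptotic to $2/(\beta t^2)$.
\end{abstract}

\tableofcontents

\section{Main result}

For $\beta>0$, the stationary Dyson Brownian motion $\lambda_1(t)\le\dots\le\lambda_N(t)$ solves
\begin{equation}\label{dbm}
d\lambda_j=\sqrt2\,dB_j+\Big(-\lambda_j+\sum_{l\ne j}\frac{\beta}{\lambda_j-\lambda_l}\Big)dt ,
\end{equation}
with invariant density proportional to $|\Delta(\lambda)|^\beta e^{-|\lambda|^2/2}$, where $\Delta$ is the Vandermonde determinant. For $\beta=1,2,4$ it is the spectrum of a real, complex or quaternionic self-adjoint matrix with Ornstein--Uhlenbeck entries \cite{Dyson}. Then $\lambda(0)$ and $\lambda(t)$ are the spectra of two Gaussian matrices with correlation $e^{-t}$. We write throughout
$$\theta=\beta/2,\qquad \kappa=2/\beta .$$

The {\bf Airy$_\beta$ process} is the limit in distribution
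\begin{equation}\label{airy}
A(t)=\lim_{N\to\infty}N^{2/3}\Big(\frac{\lambda_N(N^{-1/3}t)}{\sqrt{\theta N}}-2\Big).
\end{equation}
It exists for all $\beta>0$ \cite{Landon,GXZ,HZ}; in the notation of \cite{GXZ} it is $\mathcal A^\beta_1(2t)$. For $\beta=2$ it is the Airy process of Pr\"ahofer and Spohn \cite{PS}. The law of $A(t)$ is the Tracy--Widom distribution $F_\beta$ \cite{RRV}, which Bloemendal and Vir\'ag \cite{BV} characterized by a linear PDE with one auxiliary variable.

Johansson asked for a PDE for the joint distribution at two times. Adler and van Moerbeke \cite{AvM} found one for $\beta=2$, from the integrable structure of coupled Hermitian matrices. For $\beta=1$, Bornemann, Ferrari and Pr\"ahofer \cite{BFP} pointed to the two-time law as an unsolved problem, and left open whether the covariance decays like $t^{-2}$. We answer these questions for all $\beta$.

Fix $t>0$. For a function $\Phi(u,v;p,q,s)$, consider the equation
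\begin{equation}\label{pde}
\begin{split}
\frac2\beta\,\pl_u\Phi=\Big[\,&p\,\pl_p^2-p(u+p+q)+\Big(\pl_p-\frac t2-\frac{u-v}{2t}\Big)s\pl_s+(q-p)\,s\pl_s^2\\
&+\frac{s}{2t}\,(t+\pl_q-\pl_p)+pq\,(t+\pl_p-\pl_q)\,\pl_s\Big]\Phi ,
\end{split}
\end{equation}
and its {\em dual}, obtained by exchanging $(u,p)$ with $(v,q)$. Both are read as identities between power series $\Phi=\sum_{n\ge0}\Phi_n s^n/n!$. Call $\Phi\ne0$ {\em admissible} if the $\Phi_n(u,v;p,q)$ are smooth and nonnegative on $\R^2\times[0,\infty)^2$, and
\begin{equation}\label{norm}
\sum_{n\ge0}\frac{(2t)^n}{n!}\int_0^\infty\!\!\int_0^\infty\Phi_n^2\,(pq)^{n-1}dp\,dq
\end{equation}
is locally bounded in $(u,v)$. In particular $\Phi_0=0$ when $pq=0$.

\begin{theorem}\label{T1}
For every $\beta>0$ and $t>0$, equation \eqref{pde} and its dual have exactly one common admissible solution, up to a constant factor. The function
\begin{equation}\label{dens}
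f(u,v)=\big(\pl_p\pl_q+\pl_s\big)\Phi\,\Big|_{p=q=s=0},
\end{equation}
normalized to have integral one, is the joint density of $(A(0),A(t))$. The corresponding densities at finite $N$ converge to $f$ locally uniformly.
\end{theorem}

No initial condition, and no asymptotic condition in $u$ or $v$, is imposed. Positivity selects the solution.

\begin{theorem}\label{T2}
As $t\to\infty$, locally uniformly in $(u,v)$,
\begin{equation}\label{expansion}
\begin{split}
\mathbb P\big(A(0)\le u,\,A(t)\le v\big)={}&F_\beta(u)F_\beta(v)+\frac{2}{\beta t^2}F'_\beta(u)F'_\beta(v)\\
&+\frac{2}{\beta t^4}\Big((u+v)F'_\beta(u)F'_\beta(v)+\frac1\beta F''_\beta(u)F''_\beta(v)\Big)+O(t^{-5}).
\end{split}
\end{equation}
Moreover,
\begin{equation}\label{cov}
\lim_{t\to\infty}t^2\operatorname{Cov}\big(A(0),A(t)\big)=\frac2\beta .
\end{equation}
\end{theorem}

\noindent\underline{\it Remark:} Let $\pl_x=\pl_u+\pl_v$. The sum of \eqref{pde} and its dual is the parabolic system
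\begin{equation}\label{sum}
\begin{split}
\kappa\,\pl_x\Phi_n={}&\big[p\pl_p^2+q\pl_q^2+n(\pl_p+\pl_q-t)-up-vq-(p+q)^2\big]\Phi_n\\
&+n\Phi_{n-1}+2tpq\,\Phi_{n+1}.
\end{split}
\end{equation}
It preserves positivity, and its right hand side is symmetric for the norm \eqref{norm}. Its one-time counterpart is
\begin{equation}\label{onetime}
\kappa\,\pl_u\Phi=\big[p\pl_p^2-up-p^2\big]\Phi ,
\end{equation}
a form of the quantum Painlev\'e II equation, whose relation to $\beta$-ensembles is known \cite{Nagoya,Rumanov}.

\medskip

The proof starts from Theorem \ref{finite}, a closed linear system that determines the joint distribution of $\lambda_N$ at any number of times. We take the edge limit only for two times, because our estimates use the symmetry of \eqref{sum}. For one time, systems of this kind come from Aomoto's integration by parts in Selberg integrals \cite{Aomoto,FR}. For one particle, they are the equations for Gaussian orthant probabilities \cite{Plackett,KT}. The new point is that the system still closes for many interacting particles at several times, once the particles are labelled as in the Dunkl process \cite{RV}.

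For $\beta=2$, other differential equations for the joint distributions are given in \cite{TW,QR}. In that case \eqref{expansion} was derived conditionally in \cite{AvM}, proved by Widom \cite{Widom}, and extended in \cite{ST}. For general $\beta$, two descriptions of the whole limiting line ensemble are available. Gorin, Xu and Zhang \cite{GXZ} use Dunkl operators to write the moments of its Laplace transform as series of Brownian integrals. Huang and Zhang \cite{HZ} characterize it by a stochastic equation for its Stieltjes transform; see \cite{HXX} for universality. Neither gives an equation in finitely many variables for the law of the top curve. The tridiagonal models behind \cite{RRV,BV} have not led to a description at several times; see \cite{EJN}.

\section{The spectrum of coupled $\beta$-ensembles}

Let $s_{jl}$ exchange the coordinates $x_j,x_l$ of $x\in\R^N$, and let
$$D_j=\pl_j+\theta\sum_{l\ne j}\frac{1-s_{jl}}{x_j-x_l}$$
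be the Dunkl operators. We use the following facts from \cite{Rosler,RV,Demni}. The Dunkl kernel $K(x,y)$ is analytic, positive, symmetric, and invariant under simultaneous permutations of $x$ and $y$. It satisfies
$$D_j^xK=y_jK,\qquad K(cx,y)=K(x,cy),\qquad |\pl_x^\alpha K|\le|y|^{|\alpha|}e^{|x||y|}.$$
With $c=e^{-t}$, the formula $P_tg(x)=(e^{(1-c^2)\sum D_j^2/2}g)(cx)$ defines a reversible Markov semigroup on $\R^N$. Its transition density is proportional to
$$\exp\Big(-\frac{c^2|x|^2+|y|^2}{2(1-c^2)}\Big)K\Big(\frac{cx}{1-c^2},y\Big)|\Delta(y)|^\beta ,$$
and the increasing rearrangement of the process is \eqref{dbm}.

Fix $t_1<\dots<t_m$, and let $Q$ be the inverse of the matrix $(e^{-|t_i-t_{i'}|})$. It is tridiagonal, with positive row sums. The positions $x^1,\dots,x^m\in\R^N$ of the stationary process at these times have density
$$w=Z^{-1}\prod_{i=1}^m e^{-Q_{ii}|x^i|^2/2}|\Delta(x^i)|^\beta\prod_{i=1}^{m-1}K(-Q_{i,i+1}x^i,x^{i+1}).$$
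Write $\la\cdot\ra$ for the expectation. For $\gamma>0$ and a list $S=(S_1,\dots,S_N)$ of subsets of $\{1,\dots,m\}$, put
$$\Psi(S)=\la G_S\ra,\qquad G_S=\prod_{j=1}^N\prod_{i=1}^m(u_i-x^i_j)^{\gamma-\one(i\in S_j)}\,\one(x^i_j<u_i).$$
When $\gamma=1$ and every $S_j$ is the full set, this is $\mathbb P(\lambda_N(t_i)\le u_i,\ 1\le i\le m)$.

Let $S\pm ji$ be $S$ with $i$ added to or removed from $S_j$. Let $T^i_{jl}$ exchange the labels $j$ and $l$ at the times $t_{i+1},\dots,t_m$; it acts on functions and on lists. For $\alpha\in\R^m$, let $\alpha^j$ be the vector that equals $\alpha$ on $S_j$ and satisfies $(Q\alpha^j)_i=0$ for $i\notin S_j$.

\begin{theorem}\label{finite}
For all $\beta,\gamma>0$ and $\alpha\in\R^m$,
\begin{equation}\label{system}
\begin{split}
\sum_i\alpha_i\pl_{u_i}\Psi(S)={}&\sum_j\sum_{i\in S_j}(Q\alpha^j)_i\big[\Psi(S-ji)-u_i\Psi(S)\big]\\
&+\sum_j\sum_{i\notin S_j}(\alpha_i-\alpha_i^j)\Big[\gamma\Psi(S+ji)+\theta\sum_{l:\,i\in S_l}\Psi\big(T^i_{jl}(S+ji)\big)\Big].
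\end{split}
\end{equation}
Let $\gamma=1$ and $\sigma=\sum_{i,i'}Q_{ii'}$. On each line $u+x(1,\dots,1)$, the multiples of $\Psi$ are the only solutions of size at most $\exp(-(N\sigma+o(1))x^2/2)$ as $x\to-\infty$.
\end{theorem}

\begin{proof}
Write $x_j=(x_j^1,\dots,x_j^m)$. The equation $D_jK=y_jK$ gives
$$\frac{\pl w}{\pl x^i_j}=-(Qx_j)_i\,w+\theta\sum_{l\ne j}\frac{T^{i-1}_{jl}w+T^i_{jl}w}{x^i_j-x^i_l}.$$
Here the unpermuted terms from the two kernels have cancelled the derivative of the Vandermonde factor, and $T^0_{jl}w=T^m_{jl}w=w$. Each term is integrable because $\beta>0$. For $\gamma>2$, integrate against $G=G_S$ and change variables:
\begin{equation}\label{ibp}
-\Big\la\frac{\pl G}{\pl x^i_j}\Big\ra=-\big\la(Qx_j)_iG\big\ra+\theta\sum_{l\ne j}\Big\la\frac{T^i_{jl}G-T^{i-1}_{jl}G}{x^i_j-x^i_l}\Big\ra .
\end{equation}
The last expectation is antisymmetric in $j,l$. It vanishes unless $i$ lies in exactly one of $S_j,S_l$. If $i\in S_l\setminus S_j$, it equals $-\Psi(T^i_{jl}(S+ji))$.

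The left side of \eqref{system} is $-\sum_{i,j}\alpha_i\la\pl G/\pl x^i_j\ra$. Split $\alpha_i$ as $(\alpha_i-\alpha^j_i)+\alpha^j_i$. The first part vanishes for $i\in S_j$, and direct differentiation turns it into the terms with $\gamma$. Apply \eqref{ibp} to the second part. We have $\sum_i\alpha^j_i(Qx_j)_i=\sum_{i\in S_j}(Q\alpha^j)_ix^i_j$, and writing $-x^i_j=(u_i-x^i_j)-u_i$ gives the first line of \eqref{system}. A pair $j,l$ with $i\in S_l\setminus S_j$ contributes with the coefficient $\theta(\alpha^l_i-\alpha^j_i)=\theta(\alpha_i-\alpha^j_i)$. This proves \eqref{system} for $\gamma>2$. Analytic continuation extends it to $\gamma>0$.

On a diagonal line the system reads $\Psi'=(B-x\Gamma)\Psi$. Here $B$ is constant, and $\Gamma$ is diagonal with entries $\sum_j\alpha^j\cdot Q\alpha^j$ for $\alpha=(1,\dots,1)$. The vector $\alpha^j$ minimizes the form $Q$ given its values on $S_j$. So the largest entry is $N\sigma$, attained only when all $S_j$ are full. A nonzero wedge product of two solutions is therefore at least $\exp(-(N\sigma-\delta)x^2)$ as $x\to-\infty$, for some $\delta>0$. Hence two solutions with the stated decay are proportional. Finally $\Psi$ has this decay, by H\"older's inequality: on the support of $G_S$, the centered Gaussian variable $\sum_{i,j}(Qx_j)_i$, of variance $N\sigma$, is at most $N\sigma x+O(1)$.
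\end{proof}

Now take $m=2$ and the scaling \eqref{airy}:
$$\ep=N^{-1/3},\quad\omega=\sqrt{\theta N},\quad u_1=\omega(2+\ep^2u),\quad u_2=\omega(2+\ep^2v),\quad c=e^{-(t_2-t_1)}=e^{-\ep t}.$$
Let $F_N(t;u,v)$ and $f_N$ be the joint distribution function and density in the variables $u,v$. Let $\Sigma_N$ be the set of triples of nonnegative integers $(a,b,n)$ with
$$a+n\ge1,\qquad b+n\ge1,\qquad k:=a+b+n\le N.$$

\begin{corollary}\label{lattice}
There are functions $\Phi^N_{a,b,n}(u,v)\ge0$, equal to zero outside $\Sigma_N$, which on $\Sigma_N$ satisfy
\begin{equation}\label{disc}
\begin{split}
\kappa\,\pl_u\Phi_{a,b,n}={}&\frac1\ep\Big[\Big(1-\frac kN\Big)(a+n)\Phi_{a+1,b,n}+a\Phi_{a-1,b,n}-\Big(2a+\frac{2n}{1+c}\Big)\Phi_{a,b,n}\Big]\\
&+\ep\big[(a+n)b\,\Phi_{a,b-1,n+1}-c\,a(b+n)\Phi_{a-1,b,n+1}\big]\\
&+\frac n{1-c^2}\big[\Phi_{a,b+1,n-1}-c\,\Phi_{a+1,b,n-1}\big]-\ep\Big[ua+n\frac{u-cv}{1-c^2}\Big]\Phi_{a,b,n}
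\end{split}
\end{equation}
and the dual equation, with $(u,a)\leftrightarrow(v,b)$. Moreover,
\begin{equation}\label{read}
f_N=(1-N^{-1})\,\ep^{-2}\Phi^N_{1,1,0}+\Phi^N_{0,0,1},\qquad \pl_tF_N=-\kappa c\,\Phi^N_{0,0,1}.
\end{equation}
\end{corollary}

\begin{proof}
The integral $\Psi(S)=\Psi_{a,b,n}$ depends only on the numbers $a,b,n$ of sets $S_j$ equal to $\{1\}$, $\{2\}$, $\{1,2\}$. The exchanges in \eqref{system} do not alter these numbers. With $\alpha=(1,0)$ we get
\begin{align*}
\pl_{u_1}\Psi_{a,b,n}={}&(\gamma+\theta(a+n))\big[(N-k)\Psi_{a+1,b,n}+b\Psi_{a,b-1,n+1}\big]\\
&-c\,a(\gamma+\theta(b+n))\Psi_{a-1,b,n+1}+a\big[\Psi_{a-1,b,n}-u_1\Psi_{a,b,n}\big]\\
&+\frac n{1-c^2}\big[\Psi_{a,b+1,n-1}-c\Psi_{a+1,b,n-1}-(u_1-cu_2)\Psi_{a,b,n}\big].
\end{align*}
Put $\tilde\Psi=\gamma^{\one(a+n>0)+\one(b+n>0)}\Psi$ and let $\gamma\downarrow0$. The coefficients of the system for $\tilde\Psi$ converge, and those leading out of $\Sigma_N$ tend to zero. In the equation for $\pl_{u_1}+\pl_{u_2}$ the off-diagonal coefficients are nonnegative, and every state is reached from $(0,0,0)$ through coefficients that stay bounded below. Since $\tilde\Psi_{0,0,0}\to F_N$ locally boundedly, all components are locally bounded. A subsequence therefore converges with all derivatives. For the limit, two uses of the system give
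$$\pl_{u_1}\pl_{u_2}F_N=N(N-1)\tilde\Psi_{1,1,0}+N\tilde\Psi_{0,0,1}.$$

Next, $D_jP_t=e^{-t}P_tD_j$, and $D_j=\pl_j$ on symmetric functions. Hence, for symmetric $g,h$,
$$\pl_c\la g(x^1)h(x^2)\ra=\sum_j\la\pl_jg(x^1)\,\pl_jh(x^2)\ra .$$
This gives $\pl_c\Psi_{0,0,0}=N\gamma^2\Psi_{0,0,1}$, first for $\gamma>2$ and then for $\gamma>0$. As $\gamma\downarrow0$, the measure $\gamma\xi^{\gamma-1}d\xi$ tends to $\delta_0$. So $\gamma^2\Psi_{0,0,1}$ converges without passing to a subsequence, locally uniformly in $c$, and $\pl_cF_N=N\tilde\Psi_{0,0,1}$. Now set $\Phi^N=\omega^{k+n}\ep^n\tilde\Psi$ on $\Sigma_N$.
\end{proof}

Insert $\Phi_{a,b,n}=\Phi_n(\ep a,\ep b)$, with smooth $\Phi_n$, in \eqref{disc}. By Taylor's formula its four terms tend to
\begin{gather*}
\big[p\pl_p^2+n\pl_p-p(p+q)-\tfrac{nt}2\big]\Phi_n,\qquad \big[pq(t+\pl_p-\pl_q)+n(q-p)\big]\Phi_{n+1},\\
\tfrac n{2t}(t+\pl_q-\pl_p)\Phi_{n-1},\qquad-\big[up+\tfrac{n(u-v)}{2t}\big]\Phi_n .
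\end{gather*}
Their sum is the right side of \eqref{pde}. By summation by parts, the transposed operators also converge on {\em test functions}, by which we mean smooth functions supported on finitely many $n$ and on a compact subset of $\{p,q>0\}$. It remains to prove that $\Phi^N$ has a limit, that its boundary values converge, and that the limiting equations determine it.

\section{A Schr\"odinger operator and its lattice version}

In this section $(u,v)$ moves along a diagonal line, with parameter $x$. A {\em line solution} is a smooth nonnegative solution of \eqref{sum} on the whole line, with \eqref{norm} locally bounded. The letters $C$ and $\delta$ denote large and small positive constants.

Put $P=p+q$ and $\psi_n=((2t)^n/n!)^{1/2}(pq)^{(n-1)/2}\Phi_n$. All norms refer to $dp\,dq$ times counting measure in $n$, so that \eqref{norm} is $\|\psi\|^2=\|\psi\|_2^2$. Equation \eqref{sum} becomes $\kappa\pl_x\psi=-H\psi$, where
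\begin{gather*}
(H\psi)_n=(-\pl_pp\pl_p-\pl_qq\pl_q+\tilde V)\psi_n-J_n\psi_{n-1}-J_{n+1}\psi_{n+1},\\
\tilde V=\frac{(n-1)^2}4\Big(\frac1p+\frac1q\Big)+up+vq+P^2+tn,\qquad J_n=\sqrt{2tpqn}.
\end{gather*}
With $V=\tilde V-J_n-J_{n+1}$ and $\EE(\psi)=\sum_n\iint(p|\pl_p\psi_n|^2+q|\pl_q\psi_n|^2)$,
\begin{equation}\label{form}
\la\psi,H\psi\ra=\EE(\psi)+\sum_n\iint J_{n+1}(\psi_{n+1}-\psi_n)^2+\la\psi,V\psi\ra .
\end{equation}

The singularity on the axes is that of polar coordinates. Write $p=|z_1|^2$, $q=|z_2|^2$ with $z\in\C^2$, and $g_n=e^{i(n-1)\arg(z_1z_2)}\psi_n$. Then
\begin{equation}\label{c2}
\big(\kappa\pl_x-\tfrac14\Delta_z+tn+up+vq+P^2\big)g_n=\sqrt{2tn}\,z_1z_2\,g_{n-1}+\sqrt{2t(n+1)}\,\bar z_1\bar z_2\,g_{n+1}.
\end{equation}
By Whitney's theorem on even functions, the $g_n$ are smooth exactly when the $\Phi_n$ are smooth up to the axes and $\Phi_0$ vanishes there. Local $C^\infty$ bounds pass in both directions.

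The sum of \eqref{disc} and its dual is symmetric for the weight
$$\pi(a,b,n)=\frac{N!}{(N-k)!\,N^k}\,\frac{(a+n-1)!\,(b+n-1)!}{a!\,b!\,n!}\,\big(\ep(1-c^2)\big)^n .$$
On the lattice we put $\psi=\ep^{-1}\sqrt\pi\,\Phi$, give each site mass $\ep^2$, and set
$$p=\ep(a+n),\qquad q=\ep(b+n),\qquad P=\ep k\le\ep^{-2}.$$
For fixed $n$, we have $\ep^{-2}\pi\to(2t)^n(pq)^{n-1}/n!$. Again $\kappa\pl_x\psi=-H\psi$, where the symmetric matrix $H$ has diagonal
$$\frac1\ep\Big(2a+2b+\frac{4n}{1+c}\Big)+\ep\Big(ua+vb+n\frac{u+v}{1+c}\Big).$$
Its entries from $(a,b,n)$ to $(a+1,b,n)$ and to $(a,b-1,n+1)$ are
\begin{equation}\label{edges}
-\frac1\ep\sqrt{(1-k/N)(a+n)(a+1)}\qquad\text{and}\qquad-\sqrt{\ep\tfrac{1-c}{1+c}(a+n)b(n+1)},
\end{equation}
and likewise with $a\leftrightarrow b$. We call these $a$-edges (or $b$-edges) and $n$-edges. Let $V$ be the row sum of $H$. Extending $\psi$ by zero, put
$$\EE(\psi)=\ep\sum\big[(a+1)(\psi_{a+1,b,n}-\psi_{a,b,n})^2+(b+1)(\psi_{a,b+1,n}-\psi_{a,b,n})^2\big].$$

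The next two lemmas hold in both settings. On the lattice, $t$ is fixed and the constants do not depend on $N$. In the continuum they can be taken independent of $t\ge1$. Let $L=\max(2,|u|,|v|)$, let $\RR=\la\psi,H\psi\ra/\|\psi\|^2$, and put
$$W=1+P^2+tn+(n-1)^2\Big(\frac1p+\frac1q\Big),\qquad\Omega_R=\{W\le R,\ \min(p,q)\ge R^{-4}\}.$$
Note that $n^{4/3}\le CW$.

\begin{lemma}\label{coercive}
We have
\begin{equation}\label{coer}
\|\psi\|_4^2+\EE(\psi)+\la\psi,W\psi\ra\le C\la\psi,(H+CL^2)\psi\ra .
\end{equation}
Let $\psi,\eta\ge0$ be unit vectors with $\|\eta-\psi\|\le1/4$, and let $R\ge C(\RR(\psi)_++L^2)$. Then $\Omega_R$ carries at least half of the mass of $\psi^2$. For every set $\Omega$ with this property,
\begin{equation}\label{mass}
\|\eta\one_\Omega\|_1\ge\delta/R .
\end{equation}
\end{lemma}

\begin{proof}
In the continuum, the bound on $\EE$ and $W$ follows from $3pq\le\frac34P^2$ and
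$$2J_{n+1}|\psi_n\psi_{n+1}|\le3pq\,\psi_n^2+\tfrac23t(n+1)\psi_{n+1}^2 .$$

On the lattice, use $2\sqrt{yy'}=y+y'-(\sqrt y-\sqrt{y'})^2$. The two $a$-edges at a site have total size at most
$$\ep^{-1}(2a+n)-\frac{(n-1)^2}{12p}-\frac{P\ep a}2 .$$
If $\ep(a+b)<P/2$ and $n\ge2$, then $(n-1)^2/p\ge\delta P/\ep^2\ge\delta P^2$. The $n$-edges have size at most $CP\sqrt{n+1}\le CW^{7/8}$. Therefore $V\ge\delta W-CL^2$. For $k\le N/2$, the $a$-edges have size at least $(a+1)/(2\ep)$. The remaining terms of $\EE$ have $k>N/2$ or leave $\Sigma_N$, and there $(a+1)/\ep\le CW$. This bounds $\EE$ and $W$.

The heat kernel of $\EE$ at time $\tau$ is at most $\tau^{-2}$. In the continuum it comes from the heat kernel of $\C^2$. On the lattice each coordinate has transition probabilities $\int_0^\infty L_a(y)L_{a'}(y)e^{-y-\tau y/\ep}dy\le\ep/\tau$, since the Laguerre polynomials satisfy $|L_a(y)|\le e^{y/2}$. By Varopoulos' theorem \cite[Theorem 2.4.2]{Davies}, a symmetric sub-Markov semigroup has kernel $O(\tau^{-2})$ if and only if its form dominates $\delta\|\psi\|_4^2$, with constants depending only on each other. This proves \eqref{coer}.

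By Markov's inequality, $\{W>R\}$ has mass at most $1/4$. The set $\{W\le R\}\setminus\Omega_R$ has measure $O(R^{3/4+1/2-4})$, so the $L^4$ bound gives it mass $O(R^{-3/8})$. Finally,
$$\tfrac14\le\la\eta\one_\Omega,\psi\ra\le\|\eta\one_\Omega\|_1^{1/2}\,\|\psi\|_4 .\qedhere$$
\end{proof}

On the lattice $H+CL^2$ generates a sub-Markov semigroup, so the same theorem gives
\begin{equation}\label{sup}
\|\psi(x+1)\|_\infty\le e^{CL^2}\|\psi(x)\|.
\end{equation}
In the continuum, $H$ is self-adjoint with form domain $\{\EE(\psi)+\la\psi,W\psi\ra<\infty\}$. It has compact resolvent and a simple positive ground state. Every line solution has locally integrable energy. To see this, test the equation with $\chi^2\psi$, where $\chi$ is a cutoff to $P\le R$ and $n\le R^2$. The commutator terms are $O(1/R)\|\psi\|^2$, and \eqref{coer} applies. So line solutions evolve by the propagator of $H$, and
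$$\kappa\,\pl_x\log\|\psi\|=-\RR .$$

The next lemma is a Harnack inequality. Let $\varphi$ be the vector $\psi$ that corresponds to
$$\Phi=\frac{pq\,e^{-G(P)}}{t^n\,n!},\qquad G(P)=(1+P)^{7/4},$$
and put $\Lambda=\la\varphi,\psi\ra$.

\begin{lemma}\label{harnack}
Let $\psi\ge0$ be a line solution or a lattice solution. As long as $u$ and $v$ are bounded above,
\begin{equation}\label{harn}
\Lambda(x')\le C\Lambda(x)\quad(x-1\le x'\le x),\qquad \delta\Lambda(x)\le\|\psi(x)\|\le e^{CL^2}\Lambda(x).
\end{equation}
Consequently, if $\psi\neq0$, every unit interval contains a point where $\RR\le CL^2$.
\end{lemma}

\begin{proof}
We first show that $H\varphi\le C\varphi$. Compute in the variables $\Phi$, and drop the nonnegative terms with index $n+1$. In the continuum this gives
$$-H\varphi/\varphi\ge\delta PG'^2+tn(n-1)-C\big(1+P^2+(n+1)G'\big),$$
which is bounded below. On the lattice, the $a$-edges contribute at least
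$$\ep^{-1}\big[(1-\ep^2P)(a+n+1)e^{-\ell_+}+(a-1)_+e^{\ell_-}\big],\qquad\ell_\pm=|G(P\pm\ep)-G(P)|=\ep G'+O(\ep^2).$$
Use $e^{-\ell}\ge1-\ell$ and $e^\ell\ge1+\ell+\ell^2/2$. We get the same inequality, with $PG'^2$ replaced by $(P-\ep(n+2))_+G'^2$. If $\ep(n+2)>P/2$, then $P\le C(n+2)^{2/3}$ because $n\le\ep^{-3}$, and the term $tn(n-1)$ suffices. Thus $\kappa\Lambda'=-\la H\varphi,\psi\ra\ge-C\Lambda$, which is the first claim.

The formula for $\varphi$ gives $\|\varphi\|\le C$, and $\varphi\ge\exp(-CR^{7/8})$ on $\Omega_R$. On the lattice we use here that $N!/((N-k)!N^k)\ge e^{-k^2/N}\ge e^{-P^{3/2}}$.

Normalize $\Lambda(x)=1$ and let $y=\log\|\psi\|$. On $[x-1,x]$ we have $\Lambda\le C$, so \eqref{mass} gives $y\le C(\RR_++L^2)^{7/8}$. Since $\kappa y'=-\RR$, it follows that $y'\le-\delta y^{8/7}$ whenever $y\ge CL^2$. Whatever the value of $y(x-1)$, this forces $y(x)\le CL^2$. The last claim follows from $\int_x^{x+1}\RR=\kappa\log(\|\psi(x)\|/\|\psi(x+1)\|)\le CL^2$.
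\end{proof}

Now fix $t$ and $d$, and let $H_L$ be the continuum operator at $u=-L+d$, $v=-L-d$. Let $\mu_0<\mu_1$ be its two lowest eigenvalues and $e_L>0$ its normalized ground state. Use the coordinates $p=r^2\cos^2\vartheta$, $q=r^2\sin^2\vartheta$.

\begin{lemma}\label{gap}
For large $L$, and with $n$ treated as a real variable, $V$ attains its minimum $V_*$ at a single point. There $P_*=L/2+O(L^{2/3})$, $\vartheta_*=\pi/4+o(1)$ and $n_*\asymp L^{4/3}$. Moreover,
\begin{equation}\label{well}
V-V_*\ge\delta(P-P_*)^2+\delta\min\big(L^{5/3},\ L^{5/3}(\vartheta-\vartheta_*)^2+L^{-1}(n-n_*)^2\big),
\end{equation}
$$\mu_0=V_*+O(L^{1/2}),\qquad\mu_1-\mu_0\ge\delta L^{1/3},\qquad\|\pl_Le_L\|\le1 .$$
\end{lemma}

\begin{proof}
Write $V=(P-L/2)^2-L^2/4+V_1$, and put
$$V_0(P,\vartheta,n)=\frac{n^2}{P\sin^22\vartheta}-\sqrt{2tn}\,P\sin2\vartheta .$$
Then $V_1\ge V_0(P,\vartheta,|n-1|)-CP$ everywhere. Also $L^{-5/3}V_1(LP,\vartheta,L^{4/3}n)\to V_0$ with all derivatives, locally in the interior. The function $V_0$ is strictly convex in $n$, with minimum $-\frac34t^{2/3}P^{5/3}\sin^22\vartheta$. So for fixed $P$ it has a unique minimum in $(\vartheta,n)$, which is nondegenerate and has $\vartheta=\pi/4$.

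In a small fixed neighborhood of the rescaled minimum, the Hessian of $V$ in $(P,\vartheta,n)$ is comparable to $\operatorname{diag}(1,L^{5/3},L^{-1})$. This locates the minimum and proves \eqref{well} there. Outside that neighborhood there are two cases. If $|P-L/2|\ge CL^{5/6}$, the term $(P-L/2)^2$ dominates. Otherwise the lower bound on $V_1$ gives $V-V_*\ge\delta L^{5/3}$. This proves \eqref{well}.

For the eigenvalues we use the harmonic approximation, as in \cite{Simon}, but with two scales. Put
$$X=L^{1/4}(r-r_*),\qquad Y=L^{2/3}(\vartheta-\vartheta_*),\qquad Z=L^{-2/3}(n-n_*).$$
Take a partition of unity $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in the box $|X|,|Y|,|Z|\le L^{1/10}$ and equal to one on the box of half the size. The localization error in \eqref{form} is $O(L^{3/10})=o(L^{1/3})$. On the support of $\chi_2$ we have $V-V_*\ge\delta L^{8/15}\gg L^{1/2}$.

In the box, the density of the measure is constant up to a factor $1+O(L^{-1/2})$. The cubic Taylor remainder of $V$ is $O(L^{1/20})$, and the terms $XY$ and $XZ$ have coefficients $O(L^{1/4})$. Hence the form of $H_L-V_*$ in the box is that of
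$$L^{1/2}\big(-\tfrac14\pl_X^2+\nu_LX^2\big)+L^{1/3}\big(-(\tfrac12+o(1))\pl_Y^2-(\nu+o(1))\nabla_Z^2+\mathfrak q(Y,Z)\big),$$
up to a potential $o(L^{1/3})(1+X^2+Y^2+Z^2)$. Here $\nu_L\to2$ and $\nu>0$ are numbers, $\mathfrak q$ is a fixed positive definite quadratic form, and $\nabla_Z^2$ is the second difference quotient with mesh $L^{-2/3}$. The resulting upper and lower bounds separate the variable $X$ from $(Y,Z)$. By the min-max principle,
$$\mu_j=V_*+\tfrac12\sqrt{\nu_LL}+L^{1/3}(m_j+o(1)),\qquad j=0,1,$$
where $m_0<m_1$ are the lowest eigenvalues of $-\frac12\pl_Y^2-\nu\pl_Z^2+\mathfrak q$.

Finally $\pl_LH_L=-P$, and \eqref{well} gives $\|(P-P_*)e_L\|^2\le C(\mu_0-V_*)\le CL^{1/2}$. So $\|\pl_Le_L\|\le CL^{1/4}/(\mu_1-\mu_0)\to0$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\begin{lemma}\label{unique}
Any two line solutions on the same line are proportional. The same holds for smooth nonnegative solutions of \eqref{onetime} on $\R\times[0,\infty)$ with $\int\Phi^2dp/p$ locally bounded.
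\end{lemma}

\begin{proof}
Let $\psi_L\ne0$ be a line solution at the point $(-L+d,-L-d)$. Put $D=\RR-\mu_0\ge0$, and fix a large $M$. We claim that
\begin{equation}\label{claim}
\int_M^LD\le CL\qquad\text{for all large }L .
\end{equation}
This suffices. Indeed, the wedge product of two solutions evolves by an operator bounded below by $\mu_0+\mu_1$. So
$$\frac{\|\psi_M\wedge\tilde\psi_M\|}{\|\psi_M\|\,\|\tilde\psi_M\|}\le\exp\Big(\theta\int_M^L\big(D+\tilde D-(\mu_1-\mu_0)\big)\Big)\le e^{CL-\delta L^{4/3}}\longrightarrow0,$$
and $M$ is arbitrarily large.

\medskip\noindent{\bf (i)} Let $\eta_L\ge0$ solve the adjoint equation $\kappa\pl_L\eta=-H_L\eta$ for $L\ge M$, with $\eta_M=e_M$. The tangent $T$ of the angle between $\eta_L$ and $e_L$ satisfies
$$T'\le-\theta(\mu_1-\mu_0)T+\|\pl_Le_L\|(1+T^2).$$
By Lemma \ref{gap}, $T\le1/10$ for all $L\geq M$. Hence $\pl_L\log\la\eta_L,e_L\ra\ge-\theta\mu_0-1$.

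The pairing $\la\eta_L,\psi_L\ra$ is constant, and at most $\|\psi_M\|$. Suppose that $\RR\le CL^2$ at $L$, and that a set $\Omega$ carries half of the mass of both $\psi_L^2$ and $e_L^2$. Let $U_\tau$ be the kernel that propagates $\psi$ from $L$ to $L-\tau$, where $\tau\le1/10$. Evaluate the pairing at $L-\tau$ and apply \eqref{mass} twice:
$$\|\psi_M\|\ge L^{-C}\,\|\eta_{L-\tau}\|\,\|\psi_L\|\inf_{\Omega\times\Omega}U_\tau .$$
Since $\|\psi_M\|/\|\psi_L\|=\exp(-\theta\int_M^L\RR)$, this gives
\begin{equation}\label{deficit}
\theta\int_M^LD\le CL-\theta\tau V_*-\log\inf_{\Omega\times\Omega}U_\tau .
\end{equation}

We bound $U_\tau$ from below by the Feynman--Kac formula. The pair $(\sqrt p,\sqrt q)$ moves as the moduli of two planar Brownian motions, with weight $\exp(-\theta\int\tilde V)$. Each jump of $n$ contributes a factor $\theta J$, integrated over the time of the jump. All contributions are nonnegative, so we may keep only the paths we choose.

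\medskip\noindent{\bf (ii)} By Lemma \ref{harnack}, every unit interval contains an $L$ with $\RR\le CL^2$. Take $\tau=1/10$ and $\Omega=\Omega_R$ with $R=CL^2$. On this set $n\le CL^{3/2}$.

During an initial time $R^{-4}$, keep $(\sqrt p,\sqrt q)$ within $R^{-2}/2$ of its starting point, and let $n$ move monotonically to $1$. On these paths $\tilde V\le CR$ and $J\ge R^{-C}$, so their weight is at least $\exp(-CL^{3/2}\log L)$. Do the reverse at the end. In between, $n=1$ and $\tilde V$ has no singular term, so crossing the region $P\le CL$ has weight at least $e^{-CL^2}$. Thus \eqref{deficit} gives $\int_M^LD\le CL^2$.

\medskip\noindent{\bf (iii)} It follows that every large dyadic interval contains an $L$ with $D\le CL$. For such $L$, formula \eqref{form} and Markov's inequality allow the choice $\Omega=\{V-V_*\le CL\}$. Take $\tau=L^{-2/3}$. By \eqref{well}, two points of $\Omega$ differ by $j\le CL$ in $n$, and by at most $CL^{1/6}$ in $(\sqrt p,\sqrt q)$.

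Let $n$ move monotonically, and keep $(\sqrt p,\sqrt q)$ within distance one of the straight segment. There $J\asymp L^{5/3}$ and $\tilde V\le V_*+CL^{5/3}$. Hence
$$U_\tau\ge e^{-\theta\tau V_*-CL}\;e^{-CL^{1/3}/\tau}\;\frac{(\delta L)^j}{j!}\ge e^{-\theta\tau V_*-CL}.$$
Now \eqref{deficit} gives \eqref{claim} for these $L$, and then for all large $L$ because $D\ge0$.

\medskip
For \eqref{onetime} the operator is $-\pl_pp\pl_p+1/(4p)+up+p^2$, and the argument applies with the variables $\vartheta$ and $n$ removed. Lemma \ref{coercive} follows from the Sobolev inequality in the plane. Lemma \ref{harnack} uses $\Phi=pe^{-G(p)}$. Only the oscillator in $X$ remains in Lemma \ref{gap}, so the gap is of order $L^{1/2}$. In (ii), keep the path in $\{1/(4R)\le p\le CL\}$.
\end{proof}

We regard lattice vectors as step functions of $(p,q)$. Let $\psi^N$ and $\Lambda_N$ correspond to $\Phi^N$.

\begin{lemma}\label{converge}
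Let $(u_N,v_N)\to(u,v)$. For every $x$, the vectors $\psi^N(u_N+x,v_N+x)/\Lambda_N(u_N,v_N)$ converge weakly to the line solution with $\Lambda(0)=1$. Also $f_N/\Lambda_N$, evaluated at $(u_N,v_N)$, converges to the boundary value \eqref{dens} of this solution, which is positive.
\end{lemma}

\begin{proof}
Call the normalized vectors $\psi^N(x)$. By \eqref{coer}, \eqref{sup} and \eqref{harn}, they are bounded in $L^2$ and in $L^\infty$, locally uniformly in $x$. Their pairings with test functions are uniformly Lipschitz on bounded intervals. So a subsequence converges weakly for every $x$. The limit is nonnegative and solves \eqref{sum} in distributions off the axes. It has $\Lambda(0)=1$, because the lattice vectors $\varphi$ converge in $L^2$.

The corresponding $g_n$ are bounded and solve \eqref{c2} off $\{z_1z_2=0\}$. This set has codimension two, so logarithmic cutoffs show that \eqref{c2} holds everywhere. By parabolic regularity the $g_n$ are smooth. The limit is therefore a line solution, and Lemma \ref{unique} gives convergence of the whole sequence. The strong maximum principle gives $g_1>0$ on all of $\C^2$. Hence \eqref{dens} is positive.

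It remains to treat the boundary values. In the sector $n=0$ or $n=1$, let $H_0$ be the matrix with diagonal $2(a+b+n)/\ep$ and with only the $a$- and $b$-edges of \eqref{edges}. In $H_0$ we omit the factor $1-k/N$ and the restriction $k\le N$. Then
\begin{equation}\label{pert}
|(H-H_0)\psi^N|\le C(P^{1-n}+P^2)\|\psi^N\|_\infty .
\end{equation}
The matrix $-H_0$ is the symmetrized generator of two independent critical linear birth and death chains, with immigration when $n=1$. Put $\ell=\tau/(\tau+\ep)$. The entry of $e^{-\tau H_0}$ from the corner site to $(a,b)$ is
$$(1-\ell)^2\ell^{a+b}\quad(n=1,\text{ from }(0,0)),\qquad\sqrt{ab}\,(1-\ell)^4\ell^{a+b-2}\quad(n=0,\text{ from }(1,1)).$$
Sum the right side of \eqref{pert} against the first kernel, or against $\ep^{-1}$ times the second. The result is bounded uniformly in $N$ and $\tau\le1$. So Duhamel's formula gives, as $N\to\infty$ with $\tau$ fixed,
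\begin{align*}
\psi^N_{0,0,1}(0)&=\iint\tau^{-2}e^{-P/\tau}\,\psi_1(-\kappa\tau)\,dp\,dq+O(\tau)+o(1),\\
\ep^{-1}\psi^N_{1,1,0}(0)&=\iint\tau^{-4}\sqrt{pq}\,e^{-P/\tau}\,\psi_0(-\kappa\tau)\,dp\,dq+O(\tau)+o(1).
\end{align*}
As $\tau\to0$, the integrals tend to $\sqrt{2t}\,\Phi_1$ and $\pl_p\pl_q\Phi_0$ at the origin. Now use \eqref{read}, with $\pi(0,0,1)=\ep(1-c^2)$ and $\pi(1,1,0)=1-1/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $h_N(u,v)$ be the pairing of $\Phi^N$ with a fixed nonzero, nonnegative test function in the sector $n=1$. Lemma \ref{converge} holds for every convergent sequence $(u_N,v_N)$. So $f_N/\Lambda_N$ and $h_N/\Lambda_N$ converge locally uniformly to positive continuous functions. By \eqref{disc}, its dual, and \eqref{harn}, we have on compact sets
$$|\pl_uh_N|+|\pl_vh_N|\le C\|\psi^N\|\le C\Lambda_N\le Ch_N .$$
Thus the functions $\log h_N$ are locally uniformly Lipschitz. The probability densities $f_N$ are tight, since their marginals converge to $F_\beta$. Hence the functions $\log h_N$ are also locally bounded, and a subsequence converges locally uniformly.

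Along this subsequence, $\Phi^N$ converges weakly to some $\Phi$, which is a nonzero line solution on every diagonal. Moreover $f_N$ converges locally uniformly to its boundary value \eqref{dens}. The limit solves \eqref{pde} and its dual in distributions. Its derivatives in $p$ and $q$ are locally bounded up to the axes, by \eqref{c2}. The two equations then give smoothness in all variables. So $\Phi$ is admissible, and $\iint f=1$ by tightness.

By Lemma \ref{unique}, any other admissible solution has the form $h(u-v)\Phi$, with $h$ smooth. Equation \eqref{pde} gives $h'=0$. This proves uniqueness, and with it the convergence of the whole sequence $f_N$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $F_t$ and $f_t$ be the joint distribution function and density of $(A(0),A(t))$. For the normalized solution put
$$\Theta_n=t^n\Phi_n,\qquad\rho_t(u,v)=\Phi_1(u,v;0,0).$$
Integrate the second identity in \eqref{read} in $t$ and against a test function of $(u,v)$. Since $0\le\Phi^N_{0,0,1}\le f_N$, dominated convergence gives
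\begin{equation}\label{plackett}
\pl_tF_t=-\kappa\rho_t
\end{equation}
in the sense of distributions.

\begin{lemma}\label{bounds}
As $t\to\infty$, each $\Theta_n$ stays bounded with all its derivatives on compact subsets of $\R^2\times[0,\infty)^2$. Also $F_t(u,v)\to F_\infty(u,v):=F_\beta(u)F_\beta(v)$.
\end{lemma}

\begin{proof}
Let $\mathcal D_m=\kappa\pl_x-\frac14\Delta_z+m$. In parabolic Sobolev spaces we have the interior estimate
$$\|g\|_{H^{j+2}}+m\|g\|_{H^j}\le C\big(\|\mathcal D_mg\|_{H^j}+\|g\|_{H^j}\big),$$
where the norms on the right are taken on a slightly larger set, and $C$ does not depend on $m\ge0$. Apply it to \eqref{c2} with $j=0$ and $m=tn$. For $n\ge1$ it bounds the local $L^2$ norm of $g_n$ by $Ct^{-1/2}$ times those of $g_{n-1},g_n,g_{n+1}$. After $n$ iterations, $G_n=t^{n/2}g_n$ is locally bounded in $L^2$ by a multiple of $\sup_{|x|\le1}\|\psi(x)\|$. These functions satisfy
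$$\mathcal D_{tn}G_n=t\sqrt{2n}\,z_1z_2G_{n-1}-(up+vq+P^2)G_n+\sqrt{2n+2}\,\bar z_1\bar z_2G_{n+1}.$$
Suppose all $G_n$ are bounded in $H^j$. Apply the estimate to $G_0$, and then successively to $G_n-\sqrt{2/n}\,z_1z_2G_{n-1}$, for which the term of order $t$ cancels. This bounds all $G_n$ in $H^{j+2}$. By induction, for $p,q$ bounded and every multi-index $\alpha$,
\begin{equation}\label{local}
|\pl^\alpha_{x,p,q}\Theta_n(u,v)|\le CL^C\sup_{|x|\le1}\|\psi(u+x,v+x)\|,\qquad t\ge1.
\end{equation}
On compact sets of $(u,v)$, the right side is at most $C\Lambda(u,v)$, by Lemma \ref{harnack}. The difference of \eqref{pde} and its dual, written for the $\Theta_n$, contains no positive power of $t$. So derivatives in $u-v$ are also at most $C\Lambda$.

Now \eqref{sum} gives $\Theta_n-\Theta_{n-1}=O(\Lambda/t)$. Fix $(u,v)$, or let it converge, and consider a limit point of $\Theta_0/\Lambda(u,v)$ on its diagonal as $t\to\infty$. It solves
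$$\kappa\pl_x\Theta=\big[p\pl_p^2+q\pl_q^2-up-vq-p^2-q^2\big]\Theta .$$
It is nonzero, because the part of $\varphi$ with $n\ge1$ tends to zero in norm. The quotient $\Theta/(pq)$ solves a heat equation with a smooth potential on $\R^4\times\R^4$, so it is positive at the origin. Hence $f_t\ge\delta\Lambda$ on compact sets, for large $t$. It follows that $|\nabla f_t|\le Cf_t$. Since $\iint f_t=1$, both $f_t$ and $\Lambda$ are locally bounded. This proves the first claim.

By \eqref{pde}, each limit point of $\Theta_0$ solves \eqref{onetime} in $(u,p)$. Integrate it against nonnegative test functions of $(v,q)$ and apply Lemma \ref{unique}. The limit is then a function of $(u,p)$ times a function of $(v,q)$. So every limit point of $F_t$ is a product, and its marginals are $F_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In (i) and (ii), all error terms are locally uniform and may be differentiated. The symbol $|_0$ means evaluation at $p=q=0$. Put
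$$B_1=p\pl_p^2+\pl_p-up-p^2-\kappa\pl_u ,$$
let $B_2$ be its dual, and let $B=B_1+B_2$. For smooth $h$,
\begin{equation}\label{rules}
B_1^j(pqh)|_0=B_2^j(pqh)|_0=0,\qquad B_1B_2(pqh)|_0=h|_0 .
\end{equation}
Recall that $\Theta_0$ is divisible by $pq$.

\medskip\noindent{\bf (i)} For $n=1$ and $n=2$, equation \eqref{sum} reads
\begin{align*}
t(\Theta_1-\Theta_0)&=B\Theta_1+2pq(\Theta_2-\Theta_1),\\
2t(\Theta_2-\Theta_1)&=(B+\pl_p+\pl_q)\Theta_2+2pq(\Theta_3-\Theta_2).
\end{align*}
Since $\Theta_n-\Theta_0=O(1/t)$, the second equation gives $(\Theta_2-\Theta_1)|_0=O(t^{-2})$. Iterating the first,
$$\Theta_1=\sum_{j=0}^4t^{-j}B^j\Big(\Theta_0+\frac{2pq}t(\Theta_2-\Theta_1)\Big)+O(t^{-5}).$$
By \eqref{rules}, the second term in the parentheses contributes $O(t^{-5})$ at the origin. Therefore
\begin{equation}\label{rho}
\rho_t=\big(t^{-3}B^2+t^{-4}B^3+t^{-5}B^4\big)\Theta_0\big|_0+O(t^{-6}).
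\end{equation}

\medskip\noindent{\bf (ii)} First, $B^2\Theta_0|_0=2(f_t-\rho_t)=2f_t+O(t^{-3})$. Next, the coefficient of $s^0$ in \eqref{pde} is
$$B_1\Theta_0=\pl_p\Theta_0+pqh,\qquad h=\Theta_0-\Theta_1-t^{-1}(\pl_p-\pl_q)\Theta_1 .$$
Here $h=O(1/t)$ and $h|_0=O(t^{-2})$. From the identity $B_1\pl_p=\pl_p(B_1-\pl_p)+u+2p$ we get
$$B_1^2\Theta_0=(u+2p)\Theta_0+(\pl_p+B_1)(pqh).$$
Hence
$$B_2B_1^2\Theta_0|_0=O(t^{-2}),\qquad B_2^2B_1^2\Theta_0|_0=O(t^{-1}),\qquad B_2B_1^3\Theta_0|_0=uf_t+O(t^{-1}).$$
Insert these relations and their duals in \eqref{rho}:
$$\rho_t=\Big(\frac2{t^3}+\frac{4(u+v)}{t^5}\Big)\pl_u\pl_vF_t+O(t^{-6}).$$
By \eqref{plackett} and Lemma \ref{bounds}, $F_t=F_\infty+\kappa\int_t^\infty\rho_\tau\,d\tau$. So $F_t=F_\infty+O(t^{-2})$. Substituting twice more,
$$F_t=\Big[1+\frac\kappa{t^2}\pl_u\pl_v+\frac1{t^4}\Big(\kappa(u+v)\pl_u\pl_v+\frac{\kappa^2}2\pl_u^2\pl_v^2\Big)\Big]F_\infty+O(t^{-5}).$$
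This is \eqref{expansion}.

\medskip\noindent{\bf (iii)} By Hoeffding's formula, the covariance is $\iint(F_t-F_\infty)\,du\,dv$. The kernel $F_t-F_\infty$ is positive semidefinite, because \eqref{dbm} is reversible. By the Cauchy--Schwarz inequality and dominated convergence, \eqref{cov} will follow from
\begin{equation}\label{dom}
t^2(F_t-F_\infty)(u,u)\le Ce^{-\delta|u|}\qquad\text{for all $u$ and all large }t .
\end{equation}
Three iterations of the first equation in (i) involve only derivatives in $x,p,q$. Together with \eqref{local}, they give
\begin{equation}\label{rhobound}
\rho_t(u,u)\le Ct^{-3}(2+|u|)^C\sup_{|x-u|\le1}\|\psi(x,x)\| .
\end{equation}

For $u\ge0$, the proof of Lemma \ref{coercive} gives $\la\psi,H\psi\ra\ge\EE(\psi)+u\la\psi,P\psi\ra\ge2\sqrt u\,\|\psi\|^2$. So $\|\psi(u,u)\|\le Ce^{-u}$, and \eqref{dom} follows.

Now let $u=-L$ with $L$ large. If $t\le L^3$, use the bound $F_t(u,u)\le F_\beta(-L)\le e^{-\delta L^3}$ of \cite{RRV}. If $t\ge L^3$, choose $x_0\in[-L-2,-L-1]$ with $\RR\le CL^2$. For $R=CL^2$, the set $\Omega_R$ now lies in the sector $n=0$, where $\tilde V$ does not depend on $t$. Use the Feynman--Kac formula in this sector. Move to $p=q=|x|/4$ in unit time, with weight at least $e^{-CL^2}$. Then keep $(\sqrt p,\sqrt q)$ within distance one of this moving point, where $\tilde V\le-x^2/8$, until $x$ reaches a fixed negative value $x_1$. With \eqref{mass}, this gives
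$$C\ge\|\psi(x_1,x_1)\|\ge e^{\delta L^3}\|\psi(x_0,x_0)\| .$$
By \eqref{coer}, the supremum in \eqref{rhobound} is then at most $e^{CL^2-\delta L^3}$. Integrating in $t$ completes the proof of \eqref{dom}.
\end{proof}

\section{Appendix: remarks about $\beta=2$ and $\beta=1$}

No determinant was used above, so the known results for $\beta=2$ give an independent check of \eqref{pde}. Let $\mathsf q$ be the Hastings--McLeod solution of Painlev\'e II and $g=\log F_2$. Then $g''=-\mathsf q^2$ and $g'(v)=\mathsf q'^2-v\mathsf q^2-\mathsf q^4$. Differentiating both sides shows that
$$\int_v^\infty\big(2(v-y)\mathsf q^2+\mathsf q'^2-\mathsf q^4\big)(y)\,dy=v\,g'(v).$$
With this identity, the coefficient of $t^{-4}$ in \cite[Theorem 1.2]{AvM} becomes
$$(u+v)F_2'(u)F_2'(v)+\tfrac12F_2''(u)F_2''(v),$$
in agreement with \eqref{expansion}.

For $\beta=1$, the limiting process in the normalization of \cite{BFP} is $\frac12A(2t)$. By \eqref{cov}, its covariance is asymptotic to $1/(8t^2)$. This is also the asymptotic value of half the $\beta=2$ covariance at time $2t$. The simulations in \cite{BFP} showed these two curves to be close.

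\end{document}
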